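\documentclass[12pt]{article}
\usepackage{a4wide,amsmath,amsthm,amssymb}

\def\RR{{\mathbb R}}
\def\CC{{\mathbb C}}
\def\A{{\mathcal A}}
\def\D{{\mathcal D}}
\def\E{{\mathcal E}}
\def\F{{\mathcal F}}
\def\G{{\mathcal G}}
\def\H{{\mathcal H}}
\def\K{{\mathcal K}}
\def\L{{\mathcal L}}
\def\M{{\mathcal M}}
\def\N{{\mathcal N}}
\def\W{{\mathcal W}}
\def\Hf{{\mathcal H}_{\mathrm f}}
\def\n{{\mathsf n}}
\def\sM{{\mathsf M}}
\def\cc{{\mathbf c}}
\def\<{\langle}
\def\>{\rangle}
\def\Re{{\rm Re}\,}
\def\Ad{{\rm Ad}\,}
\def\diam{{\rm diam}}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\numberwithin{equation}{section}

\title{Particle production in two-dimensional quantum chromodynamics through Longo-Witten endomorphisms}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
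We prove that two-dimensional quantum chromodynamics with heavy quarks, realized as a Haag-Kastler net through Longo-Witten endomorphisms, has stable mesons and baryons and a nontrivial S-matrix. For the gauge group $\mathrm{SU}(3)$ there is particle production: as $g/m\to0$, a suitably prepared baryon-antibaryon pair turns into three mesons with probability at least $1/27-o(1)$.

The main step is to show that multi-hadron Haag-Ruelle states converge to scattering states of the nonrelativistic quark model.
\end{abstract}

\section{Introduction}\label{introduction}

The operator-algebraic construction of two-dimensional quantum field models starts with the observables in one wedge and recovers the local ones afterwards. Lechner carried it out for factorizing S-matrices \cite{Lechner08} (see also \cite{AL17}), and Tanimoto obtained further strictly local models by twisting tensor products with inner symmetries \cite{Tanimoto14}. All these massive models are integrable, and the number of particles never changes in a collision. Massless wedge-local nets with a phenomenon resembling particle production were found in \cite{BT13}, and the last section of \cite{Tanimoto14} asks for massive counterparts. Bischoff and Tanimoto proposed to look for non-integrable models among semigroups of Longo-Witten endomorphisms \cite{LW11} of nets on the lightray, but had no example \cite{BT15}.

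In this paper we obtain a strictly local, massive model with particle production. It is quantum chromodynamics, which since 't~Hooft's work \cite{tHooft74} has been the standard two-dimensional model of confinement. Constructive results on gauge fields with matter include the abelian models \cite{FS76, BFS79}, a sketch of the Euclidean measure for $\mathrm{SU}(2)$ with quarks \cite{KK87}, and the recent non-abelian Yang-Mills-Higgs measure on the torus \cite{BCHZ26}. For weakly coupled $P(\phi)_2$ models, scattering amplitudes are known to be nonzero because their perturbation series are asymptotic \cite{OS76, EEF76}. That method needs the particles to be present at zero coupling, which hadrons are not. To our knowledge, no scattering amplitude of a non-abelian gauge theory has been proved to be nonzero before.

We take the gauge group $\mathrm{SU}(N)$ and two flavours of quarks of mass $m>0$, and define the model by its usual light-front Hamiltonian with coupling constant $g$. For small $g/m$ we prove the following.
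\begin{itemize}
\item The corresponding Haag-Kastler net has isolated meson and baryon mass shells (Theorem \ref{th:hadrons}).
\item Incoming and outgoing states of any number of these hadrons converge, as $g/m\to0$, to those of the nonrelativistic quark model with linear potential (Theorem \ref{th:limit}).
\item For $N=3$, a baryon and an antibaryon can turn into three mesons, with a probability which stays bounded away from zero as $g/m\to0$ (Theorem \ref{th:production}). For every $N\ge2$ the scattering of two mesons is nontrivial (Theorem \ref{th:mesons}).
\end{itemize}
No cutoff remains in these statements and no expansion in $1/N$ is made.

The nonrelativistic limit of two-particle scattering in $P(\phi)_2$ was established by Dimock \cite{Dimock77}. Here the particles are composite and exchange their constituents, and the difficulty is to interchange the limits $g/m\to0$ and $t\to\infty$. The spacing of the mass shells tends to zero, so the usual Haag-Ruelle estimates apply only at times where we no longer control the nonrelativistic approximation. We therefore filter out a wide band of mass shells at once, and correct the creation operators so that they still create the required state exactly. Then the two time regimes overlap. The production process itself is a quark rearrangement, a mechanism proposed for nucleon annihilation in \cite{RS66}.

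This paper is organized as follows. Section \ref{preliminaries} fixes the notation and defines the Hamiltonian. In Section \ref{locality} we prove that it gives a local net, since the collision theory rests on this. Hadrons are found in Section \ref{hadrons}. Section \ref{scattering} treats the limit of scattering states, and Section \ref{production} contains the main results.

\section{Preliminaries}\label{preliminaries}

\subsection{Haag-Kastler nets and scattering states}\label{nets}

We use the coordinates $a_\pm=\frac12(a_0\pm a_1)$ and write the translations as $T(a)=e^{i(a_+P+a_-H)}$. The energy is $P^0=\frac12(P+H)$, the mass is $M=(PH)^{1/2}$ and the right wedge is $W_{\mathrm R}=\{a_+>0>a_-\}$. The real line is identified with the lightray $\{(x,x)\}$, on which $a_+=x$ and $a_-=0$.

A {\bf Haag-Kastler net} is an isotonous, local, Poincar\'e covariant net of von Neumann algebras with positive energy and a unique vacuum $\Omega$, which is cyclic for each local algebra. We allow a $\mathbb Z_2$-grading, so odd operators anticommute at spacelike distance. A {\bf Borchers triple} $(\M,T,\Omega)$ consists of a positive energy representation $T$ and an algebra $\M$ with an invariant, cyclic and separating vector $\Omega$, such that $\Ad T(a)(\M)\subset\M$ for $a\in W_{\mathrm R}$. A {\bf Longo-Witten endomorphism} is an endomorphism of the half-line algebra of a net on $\RR$, implemented by a unitary which commutes with $P$.

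We use Haag-Ruelle theory in the following form \cite{Araki99, Haag96}. Suppose that there is a mass gap and that $\psi_1,\dots,\psi_n$ belong to mass shells which are isolated in their respective charge sectors. Then there are outgoing ($+$) and incoming ($-$) {\bf scattering states} $\psi_1\times^\pm\cdots\times^\pm\psi_n$. They are multilinear in the $\psi_j$, and for each sign their inner products are those of a Fock space. If the $\psi_j$ have smooth wave functions with velocities in the interiors of disjoint compact intervals $I_j$, then
\begin{equation}\label{eq:HR}
\psi_1\times^\pm\cdots\times^\pm\psi_n=\lim_{t\to\pm\infty}B_1(t)\cdots B_n(t)\Omega .
\end{equation}
Here $B_j(t)$ is any polynomially bounded family of definite parity with $B_j(t)\Omega=\psi_j$ which is localized, up to $O(|t|^{-\infty})$, in the double cone with base $\{t\}\times tI_j$. The usual Haag-Ruelle operators are such families. The limit is the same for all of them, because each factor can be commuted to the right and replaced there.

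\subsection{The free fermion net}

Let $G=\mathrm{SU}(N)$, $N\ge2$, with generators $t^a$ normalized by $\mathrm{tr}\,t^at^b=\frac12\delta^{ab}$, and put $C_F=(N^2-1)/2N$. Let $E$ be $\CC^N\otimes\CC^2$ regarded as a real Euclidean space. Its complexification $E_\CC$ describes quarks and antiquarks of two flavours $\mathrm u,\mathrm d$, which we call {\bf partons}. On the fermionic Fock space $\Hf$ over $L^2(\RR_+,dq)\otimes E_\CC$ we have the number operator $\n$, the momentum $P=d\Gamma(q)$ and, with components in a real orthonormal basis, the field
\[
\Psi(x)=(2\pi)^{-1/2}\int_0^\infty\big(e^{-iqx}b(q)+e^{iqx}b^*(q)\big)\,dq .
\]
Smeared in intervals $I$, it generates the graded local net $\F(I)$ on $\RR$. This net is covariant under translations and dilations, and $\Omega$ is cyclic for each $\F(I)$. We extend an $n$-parton wave function $f(q)$ by zero to $\RR^n$. Its position form is $(2\pi)^{-n/2}\int e^{-iq\cdot x}f(q)\,dq$.

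The colour currents have the Fourier modes
\[
J^a_p=\int_0^\infty b^*(q)\cdot t^ab(q+p)\,dq+\frac12\int_0^pb(q)\cdot t^ab(p-q)\,dq\qquad(p\ge0)
\]
and $J^a_{-p}=(J^a_p)^*$. We call the second term $J^{a,2}_p$. Put $J^a(f)=\frac1{2\pi}\int\hat f(p)J^a_p\,dp$ with $\hat f(p)=\int f(x)e^{-ipx}dx$. Let $\D$ be the space of smooth vectors for $P$. The following facts are standard \cite{CR87, Wassermann98}.
\begin{enumerate}
\item[(1)] For fixed $a$, $[J^a_p,J^a_q]$ is a constant multiple of $p\,\delta(p+q)$.
\item[(2)] $\int_0^\infty\|J^a_p\Phi\|^2dp\le C\|P^{1/2}\Phi\|^2$. (Diagonalize $t^a$ and use the Sugawara formula $\int_0^\infty j_p^*j_p\,dp=P$ for each complex fermion.)
\item[(3)] For real $f\in C_c^\infty(I)$, $J^a(f)$ preserves $\D$ and is essentially self-adjoint there. The unitary $e^{iJ^a(f)}$ is an even element of $\F(I)$ and implements the multiplication of test functions by $e^{ift^a}$. In particular it normalizes every local and half-line algebra.
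\end{enumerate}

\subsection{The light-front Hamiltonian}

Let $\H\subset\Hf$ be the space of $G$-invariant vectors (colour singlets) and $\Pi$ the projection onto it. In light-cone gauge, after the gauge field and the second chirality have been eliminated, the Hamiltonian is \cite{tHooft74, HBP90, KS95}
\[
H=H_0+g^2Y,\qquad H_0=d\Gamma(m^2/q),\qquad Y(\Phi)=\frac1\pi\sum_a\int_0^\infty\|J^a_p\Phi\|^2\,\frac{dp}{p^2},
\]
acting on $\H$. From now on we take $m=1$, and sums over $a$ in norms are understood.

More precisely, $Y$ is the supremum of the bounded forms obtained by cutting off small $p$ and large $P$, hence it is closed. For singlets with finitely many partons and wave functions in $C_c^\infty$ we have $J_p\Phi=O(p)$, because $J_0\Phi=0$. So the form $H_0+g^2Y$ is densely defined and closed in $\H$, and $H$ is the associated positive operator. It commutes with $P$, with $(-1)^\n$ and with the flavour charges. Dilations scale $P$ and $H$ by reciprocal factors, so they act as Lorentz boosts.

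The first term of $J_p$ is bounded by $C\n$. By the Cauchy-Schwarz inequality we have $\|J^2_p\Phi\|^2\le Cp\int_0^p\|b(q)b(p-q)\Phi\|^2dq$ and $\n^2\le PH_0\le M^2$. Hence
\begin{equation}\label{eq:basic}
\int_0^\delta\|J_p\Phi\|^2dp\le C\delta\|\n\Phi\|^2,\qquad
\int_0^\infty\|J^2_p\Phi\|^2\frac{dp}{p^2}\le C\|(\n H_0)^{1/2}\Phi\|^2 .
\end{equation}
Since no singlet has only one parton, $M\ge2$ on $\Omega^\perp\subset\H$.

\section{Borchers triples through the gauge interaction}\label{locality}

Put $\N=\F(\RR_+)$ and $\M=\N^G|_\H$. We show that $\Ad e^{-itH}$, $t\ge0$, is a Longo-Witten endomorphism of $\M$. For this purpose we approximate it by a damped evolution, in which an auxiliary system meets the current at one point of the lightray after another. The idea comes from the cascaded systems of quantum optics \cite{Gardiner93, Carmichael93}.

\subsection{Causal contractions}

We call a contraction $A$ on $\Hf$ {\bf causal} if for each $X\in\N$ with $0\le X\le1$ there is $X'\in\N$ such that
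\begin{equation}\label{eq:causal}
A^*XA\le X',\qquad A^*(1-X)A\le1-X' .
\end{equation}
Note that then $0\le X'\le1$. Unitaries with $A^*\N A\subset\N$ are causal. Let $\G$ be the closure of $\{\tau(1-A):\tau\ge0,\ A\text{ causal}\}$ among linear maps $\D\to\Hf$, in the topology of pointwise weak convergence.

\begin{lemma}\label{lm:causal}
The set of causal contractions is convex, weakly closed and closed under products. The set $\G$ is a convex cone containing $i\RR$. If $K$ is maximal accretive with core $\D$ and $K|_\D\in\G$, then $e^{-tK}$ is causal for $t\ge0$.
\end{lemma}
\begin{proof}
For products, apply \eqref{eq:causal} twice. The function $A\mapsto\|X^{1/2}A\Phi\|^2$ is convex and weakly lower semicontinuous, and the unit ball of $\N$ is weakly compact. This gives the first statement, and the second follows because phases are causal.

By convexity and the Hahn-Banach theorem, $K$ is the pointwise norm limit on $\D$ of a net $K_\alpha=\tau_\alpha(1-A_\alpha)$. For $s>0$ the resolvent $(1+sK_\alpha)^{-1}$ is a convex combination of powers of $A_\alpha$, so it is causal. It converges strongly to $(1+sK)^{-1}$, as one checks on the dense set $(1+sK)\D$. Finally, $e^{-tK}$ is the strong limit of $(1+tK/n)^{-n}$.
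\end{proof}

\subsection{A damped Hamiltonian}

For $0<\epsilon<1$ put
\[
w(p)=w_\epsilon(p)=i(\epsilon+ip)^{-3/2}(\epsilon^4+ip)^{-1/2}.
\]
For $p>0$ we have $|w|\le p^{-2}$ and $|\arg w|\le\pi/2$, and $w_\epsilon(p)\to-i/p^2$ as $\epsilon\to0$. Fix a colour index and write $J=J^a$. By (2), the map $\Phi\mapsto(J_p\Phi)_{p>0}$ is the product of $P^{1/2}$ and a bounded operator which intertwines $P$ with $P+p$. Therefore
\begin{equation}\label{eq:creation}
\Big\|\int_0^\infty J_p^*F(p)\,dp\Big\|^2\le C\int_0^\infty\|(P+p)^{1/2}F(p)\|^2dp .
\end{equation}
Moreover $K^a=\int_0^\infty w(p)J_p^*J_p\,dp$ is the product of $P$ and a bounded accretive operator commuting with $P$. Its closure is maximal accretive with core $\D$.

\begin{lemma}\label{lm:damped}
The contractions $e^{-tK^a}$, $t\ge0$, are causal.
\end{lemma}
\begin{proof}
Put $\varrho=2\Re w\ge0$ on $\RR_+$, so that $\varrho=O(p^{-3})$. The function $w$ is analytic and $O(|p|^{-2})$ in the lower half-plane, and $w(-p)=-\overline{w(p)}$. Hence $\int_\RR w(p)e^{-ip|x|}dp=0$, which gives
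\[
D(x):=\int_\RR w(|p|)e^{ipx}dp=\int_0^\infty\varrho(p)e^{ip|x|}dp .
\]
In particular $D$ is bounded and Lipschitz.

Take real functions $\eta\in C_c^\infty((-1,1))$ with $\sum_j\eta(\cdot-j)=1$ and $\chi\in C_c^\infty$ with $\chi(0)=1$. Put $\chi_R=\chi(\cdot/R)$ and $f_j=\chi_R\,\eta(\cdot/\delta-j)$. Only finitely many $f_j$ are nonzero. On the auxiliary space $\CC e\oplus L^2(\RR_+)$ let $\xi_j(p)=\varrho(p)^{1/2}e^{ipj\delta}$ and $\sigma_j=|\xi_j\>\<e|+|e\>\<\xi_j|$, and consider
\[
U_s=\prod_j\exp\big(isJ(f_j)\otimes\sigma_j\big),
\]
where $j$ increases from left to right. Let $X\in\N$. In $U_s^*(X\otimes1)U_s$ the factors with $j<0$ act first, and they commute with $X\otimes1$. The factor with $j=0$ acts by an automorphism of $\N$ on each eigenspace of $\sigma_0$. The remaining factors belong to the tensor product of $\N$ with the auxiliary algebra. So the result lies in this tensor product, and its $(e,e)$ entry serves as $X'$ for the $(e,e)$ entry $A_s$ of $U_s$. Thus $A_s$ is causal.

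Expanding the factors from the right, we get $A_s\Phi=\Phi-s^2Z\Phi+O(s^3)$ for $\Phi\in\D$, where
\[
Z=\sum_{i<j}D\big((i-j)\delta\big)J(f_i)J(f_j)+\frac12\sum_jD(0)J(f_j)^2 .
\]
Hence $Z\in\G$. By (1), $Z=\frac12Q(L)+\<\Omega,Z\Omega\>$, where $L(x,y)=\sum_{i,j}D((i-j)\delta)f_i(x)f_j(y)$ and $Q$ is the normal ordered bilinear expression
\[
Q(L)=\frac1{4\pi^2}\iint_{p,q>0}\Big(\hat L(p,q)J_pJ_q+2\hat L(-p,q)J_p^*J_q+\hat L(-p,-q)J_p^*J_q^*\Big)dp\,dq .
\]
The imaginary part of the constant may be dropped by Lemma \ref{lm:causal}. We let $\delta\to0$ and then $R\to\infty$.

The real part of the constant is $\frac12\int\varrho(p)\|J(F_p)\Omega\|^2dp$ with $F_p=\sum_je^{ipj\delta}f_j$. Here $\|J(F)\Omega\|^2=c\int_0^\infty q|\hat F(-q)|^2dq\le C\|F\|_2\|F'\|_2$. For fixed $R$ and uniformly in small $\delta$ we have $\|F_p\|_2\le C$ and $\|F_p'\|_2\le C(1+p)$, and $F_p\to\chi_Re^{ipx}$ in $L^2$. By dominated convergence the real part tends to
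\[
\frac c2\int_0^\infty\varrho(p)\int_0^\infty q\,|\hat\chi_R(-p-q)|^2dq\,dp .
\]
The inner integral is at most $\int_{Rp}^\infty s|\hat\chi(-s)|^2ds$, so this expression vanishes as $R\to\infty$.

By (2) and \eqref{eq:creation}, the first and third terms of $Q(L)\Phi$ are bounded by $C\|(1+P)\Phi\|$ times the $L^2$-norm of $(1+|p|+|q|)\hat L$ on $\{pq>0\}$. The second term is bounded by $C\|(1+P)\Phi\|$ times the operator norm of the kernel $(1+p)^{1/2}\hat L(-p,q)$ on $L^2(\RR_+)$. In particular $L\mapsto Q(L)\Phi$ is bounded on the Sobolev space $H^1(\RR^2)$. As $\delta\to0$, the kernels $L$ are uniformly Lipschitz and converge uniformly, hence weakly in $H^1$, to $L_R=\chi_R(x)D(x-y)\chi_R(y)$.

For $R\ge1$ we have $|\hat L_R(p,q)|\le CR(1+R|p+q|)^{-4}$. So on $\{pq>0\}$ the weighted kernels are bounded in $L^2$ and tend to zero pointwise, hence weakly. The operators with kernel $L_R$ are uniformly bounded from $L^2$ to $H^1$, because $pw(p)$ is bounded. They converge strongly on $L^2$ to the Fourier multiplier $2\pi w(|p|)$. Consequently $\frac12Q(L_R)\Phi\to K^a\Phi$ weakly. Thus $K^a\in\G$ and Lemma \ref{lm:causal} applies.
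\end{proof}

\subsection{Strict locality}

\begin{proposition}\label{pr:endomorphism}
For $t\ge0$ it holds that $e^{-itH}\M e^{itH}\subset\M$.
\end{proposition}
\begin{proof}
The function $e^{-it/q}$ is inner in the upper half-plane, so $\Ad e^{-itH_0}$ maps $\N$ into itself, as in \cite{LW11}. Put $K_\epsilon=\frac{g^2}\pi\sum_aK^a-iH_0$. The operators $K^a$ are bounded on each spectral subspace $\{P\le b\}$. By the Trotter formula and Lemma \ref{lm:damped}, $e^{-tK_\epsilon}$ is causal, and so is $(1+sK_\epsilon)^{-1}$ for $s>0$. This operator commutes with $\Pi$, which is causal as an average of gauge transformations.

Let $\Phi\in\H$ lie in $\{P\le b\}$ and put $\Phi_\epsilon=(1+sK_\epsilon)^{-1}\Phi$. We multiply the identity $\<\Phi_\epsilon,(1+sK_\epsilon)\Phi_\epsilon\>=\<\Phi_\epsilon,\Phi\>$ by $e^{i\pi/16}$ and take the real part. The arguments of $1$, $-i$ and $w(p)$ for $p\ge\epsilon^4$ lie in $[-\pi/2,3\pi/8]$, so these terms contribute at least $\sin(\pi/16)$ times their moduli. For $p<\epsilon^4$ we have $|w|\le\epsilon^{-7/2}$. By \eqref{eq:basic} and $\n^2\le bH_0$, this region contributes at most $C\epsilon^{1/2}\|H_0^{1/2}\Phi_\epsilon\|^2$ in modulus, which can be absorbed. Therefore
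\[
\|\Phi_\epsilon\|^2+\|H_0^{1/2}\Phi_\epsilon\|^2+\int_0^\infty|w_\epsilon(p)|\,\|J_p\Phi_\epsilon\|^2dp
\]
stays bounded as $\epsilon\to0$.

Let $\Phi_0$ be a weak limit along a sequence. Then $H_0^{1/2}\Phi_\epsilon\to H_0^{1/2}\Phi_0$ and $|w_\epsilon|^{1/2}J_p\Phi_\epsilon\to p^{-1}J_p\Phi_0$ weakly, so $\Phi_0$ is in the form domain of $H$. For any $\Phi'$ in this domain, $\overline{w_\epsilon}|w_\epsilon|^{-1/2}J_p\Phi'$ converges in norm by dominated convergence. Testing the equation for $\Phi_\epsilon$ with $\Phi'$, we get $(1-isH)\Phi_0=\Phi$.

It follows that $(1-isH)^{-1}\Pi$ is causal. Taking powers, $A=e^{itH}\Pi$ is causal for $t\ge0$. Let $X\in\N^G$, $0\le X\le1$, and compress \eqref{eq:causal} to $\H$. The two inequalities add up to an equality, so $e^{-itH}Xe^{itH}=\Pi X'\Pi$ on $\H$. The right-hand side is the restriction of the $G$-average of $X'$, which lies in $\N^G$.
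\end{proof}

For an open region $O$, let $\A(O)$ be the von Neumann algebra on $\H$ generated by all $\Ad T(a)(\F(I)^G|_\H)$ for which the lightlike segment $a+\bar I$ is contained in $O$.

\begin{theorem}\label{th:net}
For every $g>0$, $(\M,T,\Omega)$ is a Borchers triple and $\A$ is a graded local Haag-Kastler net with a mass gap.
\end{theorem}
\begin{proof}
Isotony, covariance, positivity of energy and the gap are clear. The vacuum is unique as $\ker P=\CC\Omega$. By averaging over $G$, it is cyclic in $\H$ for each $\F(I)^G$. Two spacelike separated segments can be translated so that one lies in $\RR_-$ and the other in $\{a_+>0,\ a_-=-t\}$ with $t>0$. By Proposition \ref{pr:endomorphism} the algebra of the second one is contained in $\M$, so it graded commutes with the algebra of the first. The properties of the triple follow in the same way.
\end{proof}

\section{Hadrons}\label{hadrons}

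For a pair $\gamma=(\gamma_1,\gamma_2)$ of nonnegative integers, let $\H_\gamma\subset\H$ be the sector with $\mathrm u$-charge $\gamma_1$ and $\mathrm d$-charge $-\gamma_2$. Put $r=\gamma_1+\gamma_2$. On $\H_\gamma$ we have $\n\in\{r,r+2,\dots\}$. The $r$-parton component $\Phi_r$ of a vector $\Phi$ consists of $\mathrm u$-quarks and $\mathrm d$-antiquarks only, so $J^2_p\Phi_r=0$. We call $\gamma$ {\bf hadronic} if it is $(1,1)$, $(N,0)$ or $(0,N)$. These are the meson, baryon and antibaryon sectors.

On $r$-parton wave functions on $\RR^r$, let $\hat J^a_p=\sum_it^a_ie^{ipx_i}$. Then $J_p\Phi_r=1_+\hat J_p\Phi_r$, where $1_+$ is the indicator of $\{q_i>0\text{ for all }i\}$. On colour singlets we define the {\bf string potential}
\[
V(x)=\frac1{C_F}\sum_a\int_\RR\Big(\sum_it^a_i1_{x_i<z}\Big)^2dz=-\frac1{C_F}\sum_{i<j}\sum_at^a_it^a_j\,|x_i-x_j| .
\]
It is a nonnegative Lipschitz matrix function. From $\sum_it_i^a=0$ and $\int_0^\infty(1-\cos px)p^{-2}dp=\pi|x|/2$ we get
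\begin{equation}\label{eq:string}
\frac1\pi\int_0^\infty\|\hat J_p\Phi_r\|^2\frac{dp}{p^2}=C_F\<\Phi_r,V\Phi_r\> .
\end{equation}
For hadronic $\gamma$ there is only one colour singlet, and $V=\frac1{r-1}\sum_{i<j}|x_i-x_j|$. For $r=2,3$ this is the diameter $\diam(x)=\max_i x_i-\min_i x_i$.

Write an $n$-parton wave function as $P^{-(n-1)/2}f(P,\xi)$, where $P=\sum q_i$ and $\xi=q/P$ lies in the simplex. For $r>0$ this identifies $\H_\gamma$ with $L^2(\RR_+,dP)\otimes\K_\gamma$. The momentum and the dilations act irreducibly on the first factor, so $M=1\otimes\sM$. Likewise $PH_0=1\otimes\sM_0^2$, where $\sM_0^2=\sum_i1/\xi_i\ge\n^2$. Eigenvalues of $\sM$ are mass shells. Let $|\cdot|_{1/2}$ be the homogeneous Sobolev seminorm of order $\frac12$ on the plane $\{\sum\xi_i=1\}$.

\begin{lemma}\label{lm:size}
For hadronic $\gamma$ and $\zeta$ in the domain of $\sM$,
\[
|\zeta_r|_{1/2}^2\le Cg^{-2}\big(\|\sM\zeta\|^2-r^2\|\zeta\|^2\big)+C\|\sM\zeta\|^2 ,
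\]
where $C$ does not depend on $g$.
\end{lemma}
\begin{proof}
Fix a nonzero $f\in C_c^\infty(\RR_+)$ and put $\Phi=f\otimes\zeta$. We have
\[
\hat J_p\Phi_r=(J_p\Phi)_r-J^2_p\Phi_{r+2}+(1-1_+)\hat J_p\Phi_r .
\]
The squared norm of the last term is at most $C\sum_i\|1_{q_i<p}\Phi_r\|^2$. Integrating against $p^{-2}dp$ and using \eqref{eq:basic} and \eqref{eq:string}, we obtain $\<\Phi_r,V\Phi_r\>\le CY(\Phi)+C\|H_0^{1/2}\Phi\|^2$. Here $g^2Y(\Phi)=\|P^{-1/2}f\|^2(\|\sM\zeta\|^2-\|\sM_0\zeta\|^2)$. The differences $x_i-x_j$ act as $P^{-1}$ times derivatives in $\xi$, so the left-hand side is comparable to $|\zeta_r|^2_{1/2}$.
\end{proof}

\begin{theorem}\label{th:hadrons}
For hadronic $\gamma$ and every $g>0$, the spectrum of $\sM$ below $r+2$ consists of isolated eigenvalues of finite multiplicity. The number of eigenvalues below $r+1$ tends to infinity as $g\to0$.
\end{theorem}
\begin{proof}
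Suppose that there is an infinite orthonormal sequence $\zeta^{(l)}$ in $\{\sM\le b\}$ with $b<r+2$. By Lemma \ref{lm:size} and Rellich's theorem, $\zeta_r^{(l)}\to0$ in norm. Then $\liminf\|\sM\zeta^{(l)}\|\ge\liminf\|\n\zeta^{(l)}\|\ge r+2$, a contradiction.

On any finite-dimensional space of smooth $r$-parton vectors supported close to the centre of the simplex, $\sM^2\le(r+\frac12)^2+Cg^2$ as a form. The second claim follows by the min-max principle.
\end{proof}

In a hadronic sector we denote by $E_1$ the spectral projection $\{M<r+1\}$. Its range consists of one-particle states, to which Section \ref{nets} applies.

\section{The limit of scattering states}\label{scattering}

Define $\lambda>0$ by $C_Fg^2=2\lambda^3$. This will be the order of the velocity of the quarks. In this Section all constants are independent of small $\lambda$.

\subsection{The quark model}

Let $\L_\gamma$ be the space of $L^2$-functions of $y\in\RR^r$ with values in the colour singlets of $\gamma_1$ $\mathrm u$-quarks and $\gamma_2$ $\mathrm d$-antiquarks. No permutation symmetry is imposed. The {\bf quark model} has the Hamiltonian
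\[
h=\tfrac12k^2+V(y),\qquad k=-i\nabla_y .
\]
Since $V$ is nonnegative and Lipschitz, $\Re\<k^2\phi,V\phi\>\ge-C\|k\phi\|\|\phi\|$. So the graph norm of $h$ is equivalent to $\|\phi\|_*=\|\phi\|+\|k^2\phi\|+\|V\phi\|$.

A {\bf channel} $\cc=(c_1,\dots,c_n)$ is a partition of the $r$ partons into hadronic clusters. It determines a colour vector $e_\cc$, the product of the normalized singlets of the clusters, and the subspace $\L_\cc=\bigotimes_j\L_{c_j}\subset\L_\gamma$. On it we have $h_\cc=\sum_jh_{c_j}=\frac12k^2+V_\cc$, with a scalar potential $V_\cc$. In the integral defining $V$, the charge of a cluster to the left of $z$ annihilates $e_\cc$ unless $z$ lies in the convex hull of that cluster. Hence $\|V(y)e_\cc\|\le CV_\cc(y)$, and
\begin{equation}\label{eq:hulls}
V(y)e_\cc=V_\cc(y)e_\cc\quad\text{if the hulls of the clusters have disjoint interiors.}
\end{equation}

We need an Agmon-type estimate \cite{Agmon82} which is uniform in the energy.

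\begin{lemma}\label{lm:tail}
Let $h'$ be the sum of a positive constant-coefficient Laplacian and a scalar Lipschitz potential $V'\ge0$. For every $n$ there is $C_n$ such that, for all $b\ge0$,
\[
\|(V'-b)_+^n\phi\|\le C_n\sum_{l=0}^{n+1}\|(h'-b)^l\phi\| .
\]
\end{lemma}
\begin{proof}
Put $\theta=(V'-b)_+$. If $f$ is real, bounded and Lipschitz and vanishes where $\theta$ does, then
\[
\|\theta^{1/2}f\phi\|^2\le\Re\<f^2\phi,(h'-b)\phi\>+C\||\nabla f|\phi\|^2 .
\]
The choice $f=\min(\theta,1)$ gives $\|\theta^{1/2}\phi\|\le C(\|\phi\|+\|(h'-b)\phi\|)$. For $j\ge1$, the choice $f=\min(\theta,R)^j$ with $R\to\infty$ gives
\[
\|\theta^{j+1/2}\phi\|\le\|\theta^{j-1/2}(h'-b)\phi\|+C_j\|\theta^{j-1}\phi\| .
\]
The claim follows by induction.
\end{proof}

After removal of the centre of mass, each $h_{c_j}$ has compact resolvent, and its eigenfunctions decay rapidly by Lemma \ref{lm:tail}. Take a product of eigenfunctions and centre-of-mass packets with disjoint compact velocity supports. By \eqref{eq:hulls}, $\|(V-V_\cc)e^{-ith_\cc}\phi\|$ decays rapidly in $t$. Cook's method then gives the isometric wave operators
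\[
W^\pm_\cc=\lim_{t\to\pm\infty}e^{ith}e^{-ith_\cc}:\L_\cc\to\L_\gamma .
\]

\subsection{Finite times}

For an $r$-parton vector $f$, let $b^*[f]$ be the product of $r$ creation operators, smeared so that $b^*[f]\Omega=f$. Suppose that the momenta in $f$ stay in a fixed compact subset of $(0,\infty)$. The number of partons with such momenta is at most $CP$, so the usual number estimate gives
\begin{equation}\label{eq:bstar}
\|b^*[f]\Phi\|\le C_b\|f\|\|\Phi\|\qquad\text{for }\Phi\text{ in }\{P\le b\}.
\end{equation}

Fix $\chi\in C_c^\infty((\frac12,\frac32))$ with $0\le\chi\le1$ and $\chi=1$ near $1$. Let $\hat\phi$ be the unitary Fourier transform of $\phi\in\L_\gamma$. With $q_i=1-\lambda k_i$ we define $\iota:\L_\gamma\to\H_\gamma$ by
\[
\iota\phi=\lambda^{-r/2}\int\hat\phi(k)\prod_i\chi(q_i)\;b^*(q_1)\cdots b^*(q_r)\Omega\,dq ,
\]
with the internal indices contracted. In position space this corresponds to $y=\lambda x$. We have $\|\iota\|\le\sqrt{r!}$ and $\iota(\phi\otimes\phi')=b^*[\iota\phi]\,\iota\phi'$. As $\lambda\to0$,
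\begin{equation}\label{eq:inner}
\<\iota\phi,\iota\phi'\>\to\sum_\sigma\mathrm{sgn}(\sigma)\<\phi,\sigma\phi'\> ,
\end{equation}
where $\sigma$ permutes the quarks among themselves and the antiquarks among themselves. The rescaled energy on $\H_\gamma$ is the positive form
\[
\E=\lambda^{-2}(P^0-r)=\sum_i\frac{k_i^2}{2q_i}+\lambda^{-2}(\n-r)+\frac\lambda{C_F}Y .
\]
Put $\|\Phi\|_\E=\|(1+\E)^{1/2}\Phi\|$. By \eqref{eq:string} and the commutator bound in the next proof, $\|\iota\phi\|_\E\le C\|\phi\|_*$.

\begin{proposition}\label{pr:finite}
Let $\tau=\tau(\lambda)$ satisfy $\lambda\tau\to0$. For every $\phi\in\L_\gamma$,
\[
\|e^{-i\tau\E}\iota\phi-\iota e^{-i\tau h}\phi\|\to0\qquad(\lambda\to0).
\]
\end{proposition}
\begin{proof}
We first show that, for $\phi$ in the domain of $h$,
\begin{equation}\label{eq:residual}
|\E(\Phi,\iota\phi)-\<\Phi,\iota h\phi\>|\le C\lambda\|\Phi\|_\E\|\phi\|_* .
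\end{equation}
In the kinetic term, $k_i^2/2q_i-k_i^2/2=\lambda k_i^3/2q_i$. We put one factor $k_iq_i^{-1/2}$ on $\Phi_r$ and the rest on $\iota\phi$, which gives the required bound. In the interaction, with $\Theta=\iota\phi$,
\[
\<J_p\Phi,J_p\Theta\>=\<\hat J_p\Phi_r,1_+\hat J_p\Theta\>+\<J^2_p\Phi_{r+2},J_p\Theta\> .
\]
In the first term $1_+$ may be omitted for $p<\frac12$. Omitting it for $p\ge\frac12$ changes $\E(\Phi,\Theta)$ by $O(\lambda\|\Phi\|\|\phi\|)$. By \eqref{eq:string}, what remains contributes $\<\Phi_r,V(y)\Theta\>$. The commutator of the Lipschitz function $V$ with $\prod_i\chi(1-\lambda k_i)$ has norm $O(\lambda)$, so this equals $\<\Phi,\iota V\phi\>$ up to $O(\lambda\|\Phi\|\|\phi\|)$.

On $(r+2)$-parton states $H_0\le C(P+H_0-2r)$, hence $\|H_0^{1/2}\Phi_{r+2}\|\le C\lambda\|\Phi\|_\E$. Also $Y(\Theta)\le C\lambda^{-1}\|\phi\|_*^2$. By \eqref{eq:basic}, the second term therefore contributes $O(\lambda^{3/2}\|\Phi\|_\E\|\phi\|_*)$. This proves \eqref{eq:residual}.

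Put $\Xi=e^{i\tau\E}\iota e^{-i\tau h}\phi-\iota\phi$. Differentiating in $\tau$ and using \eqref{eq:residual}, we get $|\<\Phi,\Xi\>|\le C\lambda|\tau|\|\Phi\|_\E\|\phi\|_*$. Since $\|\Xi\|_\E\le C\|\phi\|_*$, the choice $\Phi=\Xi$ gives $\|\Xi\|^2\le C\lambda|\tau|\|\phi\|_*^2$. The general case follows by density.
\end{proof}

\subsection{Asymptotic times}

Proposition \ref{pr:finite} covers physical times $|t|\ll\lambda^{-3}$. We now make Haag-Ruelle theory effective from an earlier time $t_0$ on. Put
\[
\mu=\lambda^{3/2},\qquad\rho=\lambda^{-8/5},\qquad t_0=\lambda^{-8/3}.
\]
The number $\mu$ is the width of a band of masses and $\rho$ will bound the size of the hadrons in it. For $|t|\ge t_0$ we have
\begin{equation}\label{eq:scales}
\lambda^{-1}\le\mu^{-1}\le\rho\le|t|^{-1/40}\lambda|t| .
\end{equation}
Let $\gamma$ be hadronic, $\W=\{\sM\le r+2\mu\}\subset\K_\gamma$ and $E_\W$ the projection onto $\W$.

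\begin{lemma}\label{lm:inverse}
For small $\lambda$ there is a linear map $\Lambda$ from $\W$ to the $r$-parton vectors of $\K_\gamma$ supported in a fixed compact subset of the open simplex, such that
\[
E_\W\Lambda=1,\qquad\|(\Lambda-1)|_\W\|\to0,\qquad\sup_\xi|\partial^\beta_\xi\Lambda\zeta|\le C_\beta\rho^{r+|\beta|}\|\zeta\| .
\]
\end{lemma}
\begin{proof}
Let $\zeta\in\W$ be a unit vector. Then $\|\sM_0\zeta\|^2-r^2\le C\mu$. Hence $\|\zeta-\zeta_r\|^2\le C\mu$. The part of $\zeta_r$ outside a fixed neighbourhood of the centre of the simplex also has squared norm $O(\mu)$, because $\sum1/\xi_i$ has a strict minimum there. By Lemma \ref{lm:size}, $|\zeta_r|^2_{1/2}\le C\lambda^{-3/2}$.

Let $\Sigma\zeta$ be obtained from $\zeta_r$ by a radial mollification at scale $1/\rho$, followed by a fixed symmetric cutoff in the open simplex which equals $1$ near the centre. Then $\|\Sigma\zeta-\zeta\|^2\le C\mu+C\lambda^{-3/2}/\rho\to0$. We take $\Lambda=\Sigma\,(E_\W\Sigma|_\W)^{-1}$.
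\end{proof}

We write $\Lambda$ also for $1\otimes\Lambda$. Let $\phi\in\L_\gamma$ with $\hat\phi\in C_c^\infty$, and suppose that $|\frac1r\sum k_i-\nu|\le\eta/2$ on its support. Let $\psi$ be the component of $\iota\phi$ in $\{M\le r+\mu/2\}$. Since $P^0\ge M$ and $\|\iota\phi\|_\E$ is bounded,
\begin{equation}\label{eq:psi}
\|\psi-\iota\phi\|^2\le C\lambda^2/\mu\to0 .
\end{equation}
On the support of $\psi$ we have $P=r+O(\lambda)$. So $P^0=M+(P-M)^2/2P$ lies in $[r,r+\mu]$ there.

Fix $\varphi\in C_c^\infty((-1,2))$ with $\varphi=1$ on $[0,1]$, and write $\varphi(\omega)=\int\check\varphi(s)e^{is\omega}ds$. With $t'=(1-\lambda\nu)t$ we define
\begin{equation}\label{eq:B}
f_t=\Lambda e^{-it'P^0}\psi,\qquad
B(t)=\int\mu\check\varphi(\mu s)e^{-irs}\,\Ad e^{i(t'+s)P^0}\big(b^*[f_t]\big)\,ds .
\end{equation}

\begin{lemma}\label{lm:B}
It holds that $B(t)\Omega=\psi$. For $|t|\ge t_0$, the operators $B(t)$ and $\frac d{dt}B(t)$ are polynomially bounded in $t$. Up to $O(|t|^{-\infty})$ they are localized in the double cone with base $\{t\}\times t\lambda[\nu-9\eta,\nu+9\eta]$. The bounds are uniform in $\lambda$.
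\end{lemma}
\begin{proof}
We have $B(t)\Omega=e^{it'P^0}\varphi((P^0-r)/\mu)f_t$. The filter vanishes on $\{M>r+2\mu\}$, so we may insert $E_\W$, and the first claim follows from $E_\W\Lambda=1$.

Up to a constant, the position form of $f_t$ is
\[
f_t(x)=\int P^{(r-1)/2}e^{-iP\xi\cdot x}\Big(\Lambda e^{-it'(P+\sM^2/P)/2}\psi(P)\Big)(\xi)\,d\xi\,dP .
\]
The $\W$-valued function $\psi(P)$ is supported in an interval of length $O(\lambda)$, and $\|\partial_P^n\psi(P)\|\le C_n\lambda^{-n-1/2}$. Put $d=\max_i|x_i-\lambda\nu t|$ and suppose that $d\ge3\eta\lambda|t|$.

If $\diam(x)\ge d/3$, we integrate by parts in $\xi$. By Lemma \ref{lm:inverse}, each step gains a factor $C\rho/d$.

Otherwise $|\xi\cdot x-\lambda\nu t|\ge2d/3$, and we integrate by parts in $P$, using the spectral theorem for $\sM$. The derivative of the phase is $\xi\cdot x-\frac12t'(\sM^2/P^2-1)$. As $\mu/\lambda\to0$, the second term differs from $\lambda\nu t$ by at most $\eta\lambda|t|$ on the support. So the derivative has modulus at least $d/3$. The higher derivatives of the phase are $O(|t|)=O(d/\lambda)$. Each step therefore gains $C/(\lambda d)\le C\rho/d$.

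In both cases $|\partial_x^\beta f_t(x)|\le C_{n,\beta}\rho^r(\rho/d)^n$, and for $n=0$ this bound holds everywhere.

Since $f_t$ contains only positive momenta, $b^*[f_t]$ is a constant multiple of $\Psi(x_1)\cdots\Psi(x_r)$ smeared with $f_t(x)$. This operator is gauge invariant. Its norm is bounded by a Schwartz seminorm of the kernel, as one sees by expanding in Hermite functions. By \eqref{eq:scales}, a smooth cutoff to $d<4\eta\lambda|t|$ and a restriction to $|s|<\eta\lambda|t|$ change $B(t)$ by $O(|t|^{-\infty})$. The remaining spacetime points $(t'+s+x_i,x_i)$ lie in the stated double cone.

Finally we substitute $s\to s-t'$ in \eqref{eq:B}. Then the derivative in $t$ falls only on the filter and on $f_t$, and it gives terms of the same form.
\end{proof}

\begin{theorem}\label{th:limit}
Let $\cc=(c_1,\dots,c_n)$ be a channel and $\phi_j\in\L_{c_j}$. As $g\to0$,
\[
\big\|E_1\iota\phi_1\times^\pm\cdots\times^\pm E_1\iota\phi_n-\iota W_\cc^\pm(\phi_1\otimes\cdots\otimes\phi_n)\big\|\to0 .
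\]
\end{theorem}
\begin{proof}
We treat the sign $+$; the other is identical. Both terms define uniformly bounded operators on $\L_\cc$. So we may assume that the $\phi_j$ are as above, with a common $\eta$ and $|\nu_j-\nu_l|\ge20\eta$ for $j\ne l$. By \eqref{eq:psi} we may replace $E_1\iota\phi_j$ by $\psi_j$. Let $B_j(t)$ be given by \eqref{eq:B}.

The vector $\frac d{dt}B_j(t)\Omega$ vanishes. By Lemma \ref{lm:B} and locality, we can commute each derivative to the right and obtain $\|\frac d{dt}B_1(t)\cdots B_n(t)\Omega\|\le Ct^{-2}$ for $t\ge t_0$. In view of \eqref{eq:HR},
\begin{equation}\label{eq:cook}
\psi_1\times^+\cdots\times^+\psi_n=B_1(t_0)\cdots B_n(t_0)\Omega+o(1).
\end{equation}

Put $\tau=\lambda^2t_0=\lambda^{-2/3}$ and $\phi_j(\tau)=e^{-i\tau h_{c_j}}\phi_j$. Let $r_j$ be the number of partons in $c_j$ and $R_j=r_j+\dots+r_n$. Consider
\[
\Xi_j=e^{-it_0(P^0-R_j)}B_j(t_0)\cdots B_n(t_0)\Omega,\qquad
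\Theta_j=\iota\big(\phi_j(\tau)\otimes\cdots\otimes\phi_n(\tau)\big),
\]
with $\Xi_{n+1}=\Theta_{n+1}=\Omega$. We show by downward induction that $\Xi_j-\Theta_j\to0$.

All these vectors have uniformly bounded $P$. The graph norms of the cluster Hamiltonians are conserved and $\|Ve_\cc\|\le CV_\cc$, so $\|\Theta_j\|_\E$ is bounded. Hence
\begin{equation}\label{eq:short}
\|(e^{i\sigma(P^0-R_j)}-1)\Theta_j\|\le C\lambda|\sigma|^{1/2}.
\end{equation}
With $t'=(1-\lambda\nu_j)t_0$ and $\sigma=t'-t_0+s/\mu$, formula \eqref{eq:B} reads
\[
\Xi_j=\int\check\varphi(s)\,e^{i\sigma(P^0-R_j)}\,b^*\big[\Lambda e^{-it'(P^0-r_j)}\psi_j\big]\,e^{-i\sigma(P^0-R_{j+1})}\,\Xi_{j+1}\,ds .
\]
For fixed $s$ we have $\lambda^2\sigma=O(\lambda^{1/3})$. By the induction hypothesis and \eqref{eq:short}, the vector on which $b^*$ acts is $\Theta_{j+1}+o(1)$. The argument of $b^*$ is $\iota\phi_j(\tau)+o(1)$, by Lemma \ref{lm:inverse}, \eqref{eq:psi}, Proposition \ref{pr:finite} and $\lambda^2(t'-t_0)\to0$. By \eqref{eq:bstar} their product is $\Theta_j+o(1)$, and \eqref{eq:short} removes the last exponential. Since $\int\check\varphi=1$, dominated convergence completes the induction.

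Put $\phi=\phi_1\otimes\cdots\otimes\phi_n$. The right-hand side of \eqref{eq:cook} is now $e^{i\tau\E}\iota e^{-i\tau h_\cc}\phi+o(1)$. As $\tau\to\infty$, we can replace $e^{-i\tau h_\cc}\phi$ by $e^{-i\tau h}W^+_\cc\phi$. As $\lambda\tau\to0$, Proposition \ref{pr:finite} gives the result.
\end{proof}

\section{Particle production}\label{production}

\subsection{A rearrangement collision}

Let $N=3$. We label the quarks $1,2,3$ and the antiquarks $\bar1,\bar2,\bar3$, and consider the channels
\[
\cc^-=(123)(\bar1\bar2\bar3),\qquad\cc^+=(1\bar3)(2\bar2)(3\bar1).
\]
Fix a real, even, normalized $\beta\in C_c^\infty((-1,1))$. For $\ell>2$ and $v>0$, let $F$ be the product of the six packets $e^{ik^0y}\beta(y-y^0)$ with
\[
\begin{array}{c|cccccc}
&1&2&3&\bar3&\bar2&\bar1\\\hline
y^0&-3\ell&-\ell&0&0&\ell&3\ell\\
k^0&0&0&v&-v&0&0
\end{array}
\]
Put $\phi^\pm=Fe_{\cc^\pm}$. These are products of cluster states with the same spatial wave function.

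The two fast partons cross the slow ones in a very short time. In the past they pull the pairs $12$ and $\bar1\bar2$ apart, and in the future they carry away $\bar1$ and $1$. In each direction of time the corresponding clusters never meet again. The next lemma makes this precise.

\begin{lemma}\label{lm:collision}
It holds that $\displaystyle\lim_{\ell\to\infty}\limsup_{v\to\infty}\|W^\pm_{\cc^\pm}\phi^\pm-\phi^\pm\|=0$.
\end{lemma}
\begin{proof}
We drop the superscripts and write $t\ge0$ for the modulus of the time. In the case of $\cc^-$ all evolutions run backwards. Put $t_1=3v/4$.

{\it Times $t\le t_1$.} Let $\mathcal C$ be the polyhedral cone
\[
y_{\bar3}\le y_1\le y_2,y_{\bar2}\le y_{\bar1}\le y_3\quad\text{for }\cc^+,\qquad
y_3\le y_1,y_2\le y_{\bar1},y_{\bar2}\le y_{\bar3}\quad\text{for }\cc^- .
\]
By \eqref{eq:hulls}, on $\mathcal C$ both $V$ and $V_\cc$ act on $e_\cc$ as the scalar function $V_0$ given by
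\begin{align*}
V_0&=(y_1-y_{\bar3})+|y_2-y_{\bar2}|+(y_3-y_{\bar1})&&\text{for }\cc^+,\\
V_0&=\big(\max(y_1,y_2)-y_3\big)+\big(y_{\bar3}-\min(y_{\bar1},y_{\bar2})\big)&&\text{for }\cc^- .
\end{align*}
Let $\phi_0(t)$ be the evolution of $\phi$ under $\frac12k^2+V_0$. All three potentials are Lipschitz, so Duhamel's formula gives
\begin{equation}\label{eq:early}
\|e^{-it_1h}\phi-e^{-it_1h_\cc}\phi\|\le C\int_0^{t_1}\|\mathrm{dist}(y,\mathcal C)\phi_0(t)\|\,dt .
\end{equation}

The evolution $\phi_0(t)$ separates. We use the centre $z$ and the difference $s$ of the pair $2\bar2$ in the case of $\cc^+$, and of the pairs $12$ and $\bar1\bar2$ in the case of $\cc^-$. Each $s$ moves in a potential $\kappa|s|$, with $\kappa=1$ or $\frac12$. Initially $s$ has a fixed sign and $|s|=2\ell+O(1)$. Lemma \ref{lm:tail} with $b=2\kappa\ell$ shows that all moments of $(|s|-2\ell)_+$ are bounded, uniformly in $t$, $\ell$ and $v$.

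The other variables feel constant forces. They follow the classical trajectories
\begin{align*}
y_{\bar3}&=-vt+t^2/2,&y_1&=-3\ell-t^2/2,&z_{2\bar2}&=0&&\text{for }\cc^+,\\
y_3&=-vt+t^2/2,&z_{12}&=-2\ell-t^2/4&&&&\text{for }\cc^-,
\end{align*}
and their mirror images. The $n$-th power of a deviation has norm at most $C_n(1+t)^n$.

Insert these trajectories and $|s|\le2\ell$ in the inequalities defining $\mathcal C$. Those between slow partons hold with margin at least $2\ell+t^2/2$. Those involving a fast parton hold with margin at least $vt/4-3\ell$. If the margin is $d>0$, the fourth moment bound shows that the amount by which the inequality is violated has norm at most $C(1+t)^4/d^3$. The distance to $\mathcal C$ is at most a constant times the sum of these amounts.

The slow inequalities thus contribute $C\int_0^\infty(1+t)^4(\ell+t^2)^{-3}dt=O(\ell^{-1/2})$ to \eqref{eq:early}. The fast ones contribute $O(\ell^2/v)$ from $t\le24\ell/v$. For later times their margin is at least $vt/8$, and they contribute $O(1/v)$.

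{\it Times $t\ge t_1$.} Now $\ell$ is fixed and we use $h_\cc$. The classical velocities of the clusters are $-v/2,0,v/2$ for $\cc^+$ and $\pm v/3$ for $\cc^-$. Their classical internal energies $b$ are $v^2/4,0,v^2/4$ and $v^2/3,v^2/3$, up to terms independent of $v$, which we leave out of $b$. Let $\phi'$ be obtained from $\phi$ by smoothly cutting off the cluster velocities at distance $v/100$ from their classical values. Then $\|\phi'-\phi\|\to0$ as $v\to\infty$.

The centres of mass move freely. By non-stationary phase, the part of $e^{-ith_\cc}\phi'$ in which one of them deviates from its classical position by more than $vt/50$ is $O((vt)^{-\infty})$, also when weighted with the deviation.

The potential $V_\cc$ is linear on the support of $\phi$. So the internal Hamiltonian $h'$ of each cluster satisfies $\|(h'-b)^l\phi'\|\le C_lv^l$, where the constants may depend on $\ell$. These norms are conserved. Lemma \ref{lm:tail} therefore gives, for each cluster and all $t$,
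\[
\|(\diam-b)_+^5\,e^{-ith_\cc}\phi'\|\le Cv^6 .
\]

In a cluster of $r$ partons, each lies within $\frac{r-1}r\diam$ of the centre of mass. With the classical positions and $\diam\le b$, the gap between neighbouring hulls is at least $vt/2-v^2/8$ for $\cc^+$ and at least $2vt/3-4v^2/9$ for $\cc^-$. Both exceed $vt/14$ for $t\ge t_1$, and $\frac1{14}>\frac2{50}$. By \eqref{eq:hulls} and the Lipschitz property,
\[
\|(V-V_\cc)e^{-ith_\cc}\phi'\|\le Cv^6(vt)^{-4}.
\]
The integral over $t\ge t_1$ is $O(1/v)$. Hence $W_\cc\phi-e^{it_1h}e^{-it_1h_\cc}\phi\to0$ as $v\to\infty$. Together with \eqref{eq:early} this proves the lemma.
\end{proof}

\subsection{The S-matrix}

\begin{theorem}\label{th:production}
Let $N=3$ and $0<\epsilon<1/27$. If $g/m$ is sufficiently small, there are one-particle states $\psi_B,\psi_{\bar B}$ of a baryon and an antibaryon, and one-particle states $\psi_1,\psi_2,\psi_3$ of mesons, such that
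\[
\Phi^{\mathrm{in}}=\psi_B\times^-\psi_{\bar B},\qquad\Phi^{\mathrm{out}}=\psi_1\times^+\psi_2\times^+\psi_3
\]
are unit vectors and
\[
|\<\Phi^{\mathrm{out}},\Phi^{\mathrm{in}}\>|^2\ge\frac1{27}-\epsilon .
\]
In particular, the S-matrix of the net $\A$ does not conserve the number of particles and is not factorizing.
\end{theorem}
\begin{proof}
Apply $E_1\iota$ to the cluster factors of $\phi^-$ and $\phi^+$ and form the scattering states. By Theorem \ref{th:limit} and Lemma \ref{lm:collision}, they are as close as we like to $\iota\phi^-$ and $\pm\iota\phi^+$, if we choose first $\ell$ large, then $v$ large, then $g$ small. The sign comes from the ordering of the partons.

The three quark packets have disjoint supports, and so do the three antiquark packets. So only the identity contributes in \eqref{eq:inner}. Therefore $\|\iota\phi^\pm\|\to1$, and
\[
|\<\iota\phi^+,\iota\phi^-\>|\to|\<e_{\cc^+},e_{\cc^-}\>|=\frac1{6\sqrt{27}}\Big|\sum_{i,j,l}\varepsilon_{ijl}\,\varepsilon_{lji}\Big|=\frac1{\sqrt{27}} .
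\]
It remains to normalize the two states.
\end{proof}

The same mechanism shows interaction for any number of colours.

\begin{theorem}\label{th:mesons}
Let $N\ge2$. If $g/m$ is sufficiently small, there are one-meson states $\psi_1,\psi_2$ with $\psi_1\times^+\psi_2\ne\psi_1\times^-\psi_2$.
\end{theorem}
\begin{proof}
Take packets at rest for an antiquark $\bar1$ at $-\ell$, a quark $2$ at $\ell$ and an antiquark $\bar3$ at $3\ell$. Add a quark $4$ at $0$ with momentum $v$. Put $\cc^+=(\bar12)(\bar34)$ and $\cc^-=(4\bar1)(2\bar3)$, and define $\phi^\pm$ as before.

For mesons $V_\cc$ does not depend on $N$. So the proof of Lemma \ref{lm:collision} for three mesons applies to $\cc^+$, with the left meson omitted. After time reversal and reflection in the point $\ell$ it applies to $\cc^-$ as well. The fast quark then starts at $2\ell$, which only improves the margins.

As in Theorem \ref{th:production}, the resulting outgoing and incoming states have an inner product of modulus close to $|\<e_{\cc^+},e_{\cc^-}\>|=1/N$. Suppose that $\times^+=\times^-$ on pairs of mesons. Then this inner product would be the Fock space expression, a sum of products of inner products between a meson of $\phi^+$ and a meson of $\phi^-$. Any two such mesons have disjoint quark packets or disjoint antiquark packets. By \eqref{eq:psi} and \eqref{eq:inner}, and by density, the expression tends to zero as $g\to0$. This is a contradiction.
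\end{proof}

\section{Summary and outlook}\label{outlook}

We have shown that a semigroup of Longo-Witten endomorphisms of a gauge-invariant fermion net gives a massive, strictly local model with particle production. Its particles are confined states of quarks. Locality and the Hamiltonian play complementary roles in the proof: the first controls the times after $t_0$ and the second the times before it. By Theorem \ref{th:limit}, any nonzero transition amplitude between antisymmetric states in the channels of the quark model gives a nonzero amplitude of the relativistic theory for small $g/m$.

Several questions are not settled here. The net exists for all couplings, but our results on the existence of hadrons and on their scattering require small $g/m$, and we have no explicit threshold. We have not proved asymptotic completeness. For $N>3$ we expect a baryon and an antibaryon to produce $N$ mesons; by Theorem \ref{th:limit} this is a question about a Schr\"odinger operator for $2N$ particles. Production through the creation of quark pairs is a smaller effect, which our limit does not see. Finally, the model has been defined by its light-front Hamiltonian, and we have not compared it with a Euclidean or lattice construction.

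\end{document}
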